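\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathpazo}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{Remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ex}{\operatorname{ex}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}

\title[Sparse Bipartite Graphs]{On the Tur\'an Number of Sparse Bipartite Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a bipartite graph $H$ containing a cycle, let $\beta(H)$ be the maximum of $(e(F)-v(F)+1)/e(F)$ over the subgraphs $F$ of $H$. Random graphs show that $\ex(n,H)=\Omega(n^{1+\beta(H)})$. We prove that $\ex(n,H)=O(n^{1+48\beta(H)})$ for every such $H$. Thus the distance from $1$ of the Tur\'an exponent of any bipartite graph is determined by its density, up to an absolute constant factor. We also prove the sharp bound $O(n^{1+1/k})$ for a class that contains the generalized theta graphs of girth $2k$ and all subdivisions whose paths have even lengths at least $k$.
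\end{abstract}

\maketitle

\section{Introduction}

The Tur\'an number $\ex(n,H)$ is the largest number of edges in an $n$-vertex graph with no subgraph isomorphic to $H$. The Erd\H{o}s--Stone--Simonovits theorem gives its asymptotic value unless $H$ is bipartite. For bipartite $H$, the basic problem is to read off the \emph{Tur\'an exponent}
\[
\alpha(H)=\limsup_{n\to\infty}\frac{\log \ex(n,H)}{\log n}
\]
from the structure of $H$; see the survey~\cite{FurS}. Every rational number in $[1,2]$ is now known to occur as an exponent (see~\cite{rational}), but $\alpha(H)$ is unknown even for $H=C_8$.

Much work has gone into finding graphs whose exponent is close to $1$. Bondy and Simonovits~\cite{BS} proved that $\ex(n,C_{2k})=O(n^{1+1/k})$. Faudree and Simonovits~\cite{FS} obtained the same bound for the theta graph $\theta_{k,t}$, formed by $t$ internally disjoint paths of length $k$ with common ends, and Conlon~\cite{Conlon} showed that it is tight for large $t$. Liu and Yang extended the upper bound to bipartite generalized theta graphs of girth $2k$, in which the paths may have different lengths~\cite{LY}. They later extended it to connected bipartite graphs of girth $2k$ that become forests after the deletion of one vertex~\cite{LY2}. A second line of work, going back to Kostochka and Pyber~\cite{KP}, concerns subdivisions. Jiang and Seiver~\cite{JS} proved the bound $O(n^{1+16/k})$ when the edges of a graph are replaced by paths of even lengths at least $k$. After work of Conlon, Janzer and Lee~\cite{CJL}, Janzer~\cite{Jsub} obtained $O(n^{1+1/k})$ for multigraphs when all paths have the same even length $k$.

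Each of these results requires $H$ to have a special shape. The standard bound for arbitrary bipartite graphs is due to Alon, Krivelevich and Sudakov~\cite{AKS}: if $H$ is $r$-degenerate, then $\ex(n,H)=O(n^{2-1/(4r)})$. This determines $2-\alpha(H)$ up to a constant factor. However, it never gives an exponent below $15/8$ for a graph with a cycle, so it does not tell us which graphs have exponent close to $1$. In this paper we answer that question, in terms of the following parameter.

\begin{definition}\label{def:beta}
For a graph $H$ with at least one edge, put
\[
\beta(H)=\max_{F\subseteq H,\ e(F)\geq 1}\frac{e(F)-v(F)+1}{e(F)} .
\]
\end{definition}

For connected $F$, the ratio is the proportion of edges that must be deleted from $F$ to leave a tree. In particular, $\beta(H)>0$ exactly when $H$ contains a cycle, and $1/(1-\beta(H))$ is the fractional arboricity of $H$. Our main result is the upper bound in the next theorem. The lower bound is the classical one from random graphs.

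\begin{theorem}\label{main}
Let $H$ be a bipartite graph containing a cycle, and let $\beta=\beta(H)$. Then $\ex(n,H)=\Omega(n^{1+\beta})$, and for every $n$,
\begin{equation}
\ex(n,H)\leq 10^9\beta^{-4}\,v(H)\, n^{1+48\beta}.
\end{equation}
\end{theorem}

The degeneracy of $H$ is less than $2/(1-\beta)$. Combining Theorem~\ref{main} with~\cite{AKS}, we therefore have
\begin{equation}
\beta\leq \alpha(H)-1\leq 48\beta
\qquad\text{and}\qquad
\frac{1-\beta}{8}\leq 2-\alpha(H)\leq 1-\beta
\end{equation}
for every bipartite graph with a cycle. So the exponent is controlled by density at both ends of the interval $[1,2]$. To our knowledge, it was not previously known that $\alpha(H)\to1$ whenever $\beta(H)\to0$.

\begin{Remark}
The upper bound has content only for $\beta<1/48$, and we do not expect $48$ to be optimal. It cannot be replaced by a constant smaller than $2$, because $\beta(C_{2k})=1/(2k)$ and $\ex(n,C_{2k})=\Theta(n^{1+1/k})$ for $k=2,3,5$ (see~\cite{Wenger}).
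\end{Remark}

We record three consequences.

\begin{corollary}\label{cor:apps}
\begin{enumerate}[(a)]
\item If $H$ is a planar bipartite graph of finite girth $g$, then $\ex(n,H)$ is $\Omega(n^{1+1/g})$ and $O(n^{1+96/g})$.
\item Every finite family $\cH$ of bipartite graphs, each containing a cycle, has a member $H$ with $\ex(n,H)/n=O\big((\ex(n,\cH)/n)^{48}\big)$.
\item If $T$ is a balanced rooted tree of density $\rho$, then $\ex(n,T^\ell)=O(n^{1+48(1-1/\rho)})$ for every $\ell$.
\end{enumerate}
\end{corollary}

Part (b) is a polynomial form of the Erd\H{o}s--Simonovits compactness conjecture, whose original form was disproved in~\cite{OpenAI}. Part (c) is the bound proposed by Bukh and Conlon~\cite{BC}, up to the factor $48$. The relevant definitions are recalled in the appendix.

We derive Theorem~\ref{main} from a bound for graphs that can be built by repeatedly attaching long paths. We use the following notion (see~\cite{NO}).

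\begin{definition}\label{def:path}
Let $p\geq2$. A graph is \textbf{$p$-path-degenerate} if each of its non-empty subgraphs $F$ contains a vertex of degree at most $1$, or a path of length $p$ whose internal vertices all have degree $2$ in $F$.
\end{definition}

\begin{theorem}\label{ears}
Every $p$-path-degenerate bipartite graph $H$ satisfies
\begin{equation}
\ex(n,H)\leq 10^9p^4\,v(H)\,n^{1+16/p}.
\end{equation}
\end{theorem}

The example $\theta_{p,t}$ shows that this is tight up to the constant $16$. The difference from a subdivision is that a new path may be attached to internal vertices of earlier paths, and this may be repeated any number of times. To handle it, we find a subgraph in which \emph{every} two vertices are joined by many short disjoint paths \emph{inside the same subgraph} (Proposition~\ref{prop:core}).

When all paths are attached to one small tree, our method gives the exact exponent. A \emph{spider} is a tree formed by paths, called legs, that start at a common center and are otherwise disjoint.

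\begin{theorem}\label{spider}
Let $k\geq 2$, and let $T$ be a spider whose legs have length at most $k-1$. Let $H$ be obtained by adding paths between pairs of distinct vertices of $T$, internally disjoint from $T$ and from each other. Suppose that an added path whose ends are at distance $r$ in $T$ has length at least $\max\{r,2k-r\}$, and that this length has the same parity as $r$. Then
\begin{equation}
\ex(n,H)\leq 8\,v(H)^3\,n^{1+1/k}.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:sub}
Let $k\geq2$, and let $H$ be a bipartite graph obtained from a loopless multigraph by replacing the edges with internally disjoint paths of lengths at least $k$. If $k$ is odd, or if all the lengths are even, then $\ex(n,H)=O(n^{1+1/k})$.
\end{corollary}

Both statements are tight for $\theta_{k,t}$ with $t$ large. Theorem~\ref{spider} contains the upper bound of~\cite{LY}. Corollary~\ref{cor:sub} contains Janzer's theorem quoted above, and replaces the $16/k$ of Jiang and Seiver by $1/k$.

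Several ideas in the proofs come from earlier work. The counting of degenerate closed walks through log-convexity is due to Janzer~\cite{Jrain}, and the weighting by degrees to Kim, Lee, Liu and Tran~\cite{KLLT}. Lemma~\ref{lem:repeat} is a version of their estimates. We create independence by conditioning on a few random vertices, as in dependent random choice~\cite{DRC}. Cleaning of path families is used in~\cite{BT,LY2}. The closest precedent for Proposition~\ref{prop:core} that we know is the router decomposition of Chuzhoy and Parter~\cite{CP}. It provides subgraphs that route demands internally and tolerate edge failures, using paths of length polynomial in $k$ in graphs with $n^{1+O(1/k)}$ edges. Like them, we take the subgraph to be a pruned union of connecting paths. Here the paths have a prescribed length, linear in $k$, and avoid prescribed vertices.

Section~\ref{sec:notation} introduces the random closed walk on which all the proofs rest. Theorems~\ref{main} and~\ref{ears} are proved in Section~\ref{sec:main}. Theorem~\ref{spider} and Corollary~\ref{cor:sub} are proved in Section~\ref{sec:spider}.

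\section{Basic Notation and Useful Lemmas}\label{sec:notation}

We write $v(G)$ and $e(G)$ for the numbers of vertices and edges of $G$. The length of a walk is its number of edges, and a path is a walk with no repeated vertex. We start with two elementary facts.

\begin{lemma}\label{lem:mindeg}
Let $d>0$. A graph with $n$ vertices and at least $2dn$ edges has a non-empty bipartite subgraph of minimum degree at least $d$.
\end{lemma}

\begin{proof}
Take a bipartite subgraph with at least $dn$ edges, and repeatedly delete vertices of degree less than $d$. Fewer than $dn$ edges are deleted in total.
\end{proof}

\begin{lemma}\label{lem:thread}
If $0<\beta(H)<1/3$, then $H$ is $p$-path-degenerate for $p=\lceil 1/(3\beta(H))\rceil$.
\end{lemma}

The proof of Lemma~\ref{lem:thread} is in the appendix.

For the rest of this section, $k\geq2$ is an integer and $G$ is a non-empty bipartite graph with at most $n$ vertices and minimum degree at least $d>0$. Put
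\begin{equation}\label{eq:kappa}
\kappa=n^{1/k},\qquad \varepsilon=\kappa/d .
\end{equation}
Let $M$ be the transition matrix of the simple random walk on $G$, so that $M(u,v)=1/\deg(u)$ if $uv$ is an edge and $M(u,v)=0$ otherwise. Let $\tau_j=\operatorname{tr}M^{2j}$. The \textbf{random closed walk} $X=(X_i)_{i\in\mathbb Z/2k\mathbb Z}$ is defined by
\begin{equation}\label{eq:law}
\Pr(X=x)=\frac1{\tau_k}\prod_{i\in\mathbb Z/2k\mathbb Z}\frac1{\deg(x_i)}
\end{equation}
for each closed walk $x$ of length $2k$ in $G$. Two properties follow directly from~\eqref{eq:law}.
\begin{enumerate}
\item[(X1)] The law of $X$ is invariant under the rotation $i\mapsto i+1$ and the reflection $i\mapsto -i$.
\item[(X2)] Given $X_i$ and $X_{i+k}$, the two halves $(X_i,X_{i+1},\dots,X_{i+k})$ and $(X_i,X_{i-1},\dots,X_{i-k})$ are independent and identically distributed.
\end{enumerate}
A set of indices of the form $\{i+1,\dots,i+k-1\}$ is called a \textbf{window}.

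\begin{lemma}\label{lem:repeat}
\begin{enumerate}[(a)]
\item For distinct indices $i$ and $j$, we have $\Pr(X_i=X_j)\leq\varepsilon$.
\item We have $\E\big[\deg(X_0)\,\mathbf 1_{\{X_1=X_{-1}\}}\big]\leq\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta$ be the diagonal matrix of degrees. The matrix $\Delta^{1/2}M\Delta^{-1/2}$ is symmetric. So the eigenvalues $\lambda_s$ of $M$ are real, and for each vertex $v$ there are numbers $c_s(v)\geq0$ such that $M^{2j}(v,v)=\sum_s c_s(v)\lambda_s^{2j}$ for all $j\geq1$. Since $1$ is an eigenvalue, $\tau_k\geq1$. By H\"older's inequality,
\begin{equation}\label{eq:ratio}
\tau_{k-1}\leq n^{1/k}\tau_k^{1-1/k}\leq\kappa\,\tau_k .
\end{equation}

For (a), since $G$ is bipartite and (X1) holds, it suffices to bound $\Pr(X_0=X_{2j})$ for $1\leq j\leq k-1$. The sequence $j\mapsto M^{2j}(v,v)$ is log-convex, again by H\"older's inequality. Also $M^2(v,v)\leq 1/d$. Hence
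\[
M^{2j}(v,v)\,M^{2k-2j}(v,v)\leq M^2(v,v)\,M^{2k-2}(v,v)\leq \frac1d\,M^{2k-2}(v,v).
\]
Summing over $v$ and dividing by $\tau_k$ gives $\Pr(X_0=X_{2j})\leq\tau_{k-1}/(d\tau_k)\leq\varepsilon$.

For (b), the expectation equals
\[
\frac1{\tau_k}\sum_{a,u}\deg(a)\,M(a,u)\,M^{2k-2}(u,u)\,M(u,a)
=\frac1{\tau_k}\sum_u M^{2k-2}(u,u)=\frac{\tau_{k-1}}{\tau_k},
\]
which is at most $\kappa$ by~\eqref{eq:ratio}.
\end{proof}

For random variables $V$ and $U$ with finitely many values, define the \textbf{collision probability}
\[
\col(V\mid U)=\E\sum_v\Pr(V=v\mid U)^2 .
\]
It is the probability that two conditionally independent samples of $V$, given $U$, are equal. The next lemma says that a vertex of $X$ is unlikely to fall in any small set chosen from outside a window around it.

\begin{lemma}\label{lem:spread}
\begin{enumerate}[(a)]
\item Let $j$ belong to a window, and let $U$ be a list of coordinates of $X$ whose indices lie outside that window. Then $\col(X_j\mid U)\leq\varepsilon$.
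\item Let $V,U$ be arbitrary, and let $S$ be a random set of size at most $t$ that is conditionally independent of $V$ given $U$. Then $\Pr(V\in S)\leq\sqrt{t\col(V\mid U)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), we may assume that the window is $\{1,\dots,k-1\}$. Let $U^\ast$ be the list of all coordinates outside it. Since $U$ is a function of $U^\ast$, Jensen's inequality gives $\col(X_j\mid U)\leq\col(X_j\mid U^\ast)$. By (X2) and Lemma~\ref{lem:repeat}(a),
\[
\col(X_j\mid U^\ast)=\col(X_j\mid X_0,X_k)=\Pr(X_j=X_{-j})\leq\varepsilon .
\]
For (b), the Cauchy--Schwarz inequality gives
\[
\Pr(V\in S\mid U,S)=\sum_{v\in S}\Pr(V=v\mid U)\leq\Big(t\sum_v\Pr(V=v\mid U)^2\Big)^{1/2}.
\]
Take expectations and use the concavity of the square root.
\end{proof}

\section{Proof of Theorems~\ref{main} and~\ref{ears}}\label{sec:main}

Both theorems follow from one statement about the host graph.

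\begin{prop}\label{prop:core}
Let $k\geq2$ and $t\geq1$ be integers. Every graph with $n$ vertices and at least $10^9k^4t\,n^{1+2/k}$ edges has a non-empty bipartite subgraph $G^\ast$, of minimum degree greater than $t$, with the following property.

Let $z,z'$ be distinct vertices of $G^\ast$ and let $S\subseteq V(G^\ast)\setminus\{z,z'\}$. Let $\ell\geq 8k-8$ be an integer that is even if $z,z'$ lie on the same side of $G^\ast$ and odd otherwise. If $|S|+\ell+1\leq t$, then $G^\ast-S$ contains a path of length exactly $\ell$ from $z$ to $z'$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{ears} using Proposition~\ref{prop:core}]
The bound is trivial for $p\leq16$, so let $p>16$. Put $k=\lfloor p/8\rfloor+1$ and $t=v(H)$. Then $2\leq k\leq p$ and $8k-8\leq p<8k$. Hence a graph with $n$ vertices and more than $10^9p^4t\,n^{1+16/p}$ edges has a subgraph $G^\ast$ as in the proposition.

Fix a bipartition of $H$ and match its sides with those of $G^\ast$. We show, by induction on $v(F)$, that every subgraph $F$ of $H$ has an embedding in $G^\ast$ that respects the sides. The empty graph is the base case.

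Suppose that $F$ has a vertex $x$ of degree at most $1$. Embed $F-x$ first. Every degree in $G^\ast$ exceeds $t$, and hence so does the size of each side. So there is an unused vertex to which $x$ can be sent.

Otherwise, $F$ has a path of length $p$ whose internal vertices have degree $2$. Delete these internal vertices and embed the remaining graph. Let $z,z'$ be the images of the ends of the path, and let $S$ be the set of all other images. Then $|S|+p+1=v(F)\leq t$, and $p$ has the required parity because the embedding respects the sides. A path of length $p$ from $z$ to $z'$ in $G^\ast-S$ completes the embedding.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The upper bound is trivial if $\beta\geq1/48$. Otherwise, by Lemma~\ref{lem:thread}, $H$ is $p$-path-degenerate for an integer $p$ with $1/(3\beta)\leq p\leq1/\beta$. Now apply Theorem~\ref{ears}.

For the lower bound, choose $F\subseteq H$ attaining the maximum in Definition~\ref{def:beta}. In the random graph with edge probability $n^{\beta-1}$, the expected number of copies of $F$ is at most $n^{v(F)-(1-\beta)e(F)}=n$. The expected number of edges is $(1/2+o(1))n^{1+\beta}$. Deleting one edge from each copy of $F$ gives the bound.
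\end{proof}

The remainder of this section is the proof of Proposition~\ref{prop:core}. We first construct a random path whose two ends are independent. We then clean the family of its possible values, and finally use the surviving paths to join arbitrary pairs of their vertices.

\subsection{Setup of the Proof}

Put
\[
d=10^8k^4t\,n^{2/k},\qquad \eta=\frac1{100k}.
\]
By Lemma~\ref{lem:mindeg}, the given graph has a bipartite subgraph $G$ of minimum degree at least $d$. We use the notation of Section~\ref{sec:notation} for $G$. By~\eqref{eq:kappa},
\begin{equation}\label{eq:eta}
\varepsilon\leq t\varepsilon\leq t\kappa\varepsilon=\eta^4 .
\end{equation}

Sample the random closed walk $X$ and put $W=X_k$. Form a second closed walk $Y$ as follows. Keep $Y_i=X_i$ for $i\in\{-1,0,1\}$, and draw $(Y_2,\dots,Y_{2k-2})$ afresh from the conditional law of $(X_2,\dots,X_{2k-2})$ given $X_{-1},X_0,X_1$. Let $\mu_{a,w}$ be the conditional law of $X_1$ given $X_0=a$ and $X_k=w$. The construction, together with (X1) and (X2), gives the following.
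\begin{enumerate}
\item[(Y1)] $Y$ has the same law as $X$, and the joint law of $W$ and $Y$ is invariant under the reflection $Y_i\mapsto Y_{-i}$.
\item[(Y2)] Given $Y_{-1},Y_0,Y_1$, the vertex $W$ is independent of $Y$.
\item[(Y3)] Given $Y_0=a$ and $W=w$, the vertices $Y_1$ and $Y_{-1}$ are independent, and each has law $\mu_{a,w}$.
\end{enumerate}

We will eventually fix $Y_0$ and $W$ and work with the walk $Y_1Y_2\cdots Y_{2k-1}$, whose ends are then independent by (Y3). The next lemma shows that this walk still avoids small sets that depend on $Y_0$ and $W$. Part (d) is the key estimate, since there the relevant window contains the vertex $Y_1$, on which $W$ depends.

\begin{lemma}\label{lem:avoid}
In each statement below, $S$ is an arbitrary function whose values are sets of at most $t$ vertices.
\begin{enumerate}[(a)]
\item $\Pr\big(Y_1\in S(Y_0,W)\big)\leq\eta^2$.
\item $\Pr\big(Y_{i+1}\in S(Y_0,W,Y_i)\big)\leq\eta^2$ for $1\leq i\leq k-1$.
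\item $\Pr\big(Y_j\in S(Y_0,W,Y_1,Y_{-1})\big)\leq\eta^2$ for $2\leq j\leq 2k-2$.
\item $\Pr\big(Y_j\in S(Y_0,W,Y_k)\big)\leq\eta$ for $1\leq j\leq k-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $(Y_0,Y_1,W)=(X_0,X_1,X_k)$, part (a) follows from Lemma~\ref{lem:spread} and~\eqref{eq:eta}.

For (b), use the window $\{i+1,\dots,i+k-1\}$. For (c), use one of the windows $\{2,\dots,k\}$ and $\{k,\dots,2k-2\}$ that contains $j$. In each case the window avoids the indices $-1,0,1$. Let $U$ list the coordinates of $Y$ outside it. The random set is a function of $U$ and $W$, so by (Y2) it is conditionally independent of $Y$ given $U$. By (Y1) and Lemma~\ref{lem:spread}, the probability is at most $\sqrt{t\varepsilon}\leq\eta^2$.

We turn to (d). Write
\begin{align*}
\nu(u\mid a,v)&=\Pr(X_1=u\mid X_0=a,\ X_{-1}=v),\\
q(w\mid a,v)&=\Pr(X_k=w\mid X_0=a,\ X_{-1}=v),\\
\pi(z\mid a,b)&=\Pr(X_j=z\mid X_0=a,\ X_k=b).
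\end{align*}
Consider the three positive random variables
\[
\sigma_1=\deg(Y_0)\,\mu_{Y_0,W}(Y_1),\qquad
\sigma_2=\frac1{\deg(Y_0)\,\nu(Y_1\mid Y_0,Y_{-1})},\qquad
\sigma_3=\pi(Y_j\mid Y_0,Y_k).
\]
By (X2), the expectation of $\sigma_1$ is the one in Lemma~\ref{lem:repeat}(b). Given $Y_0$ and $Y_{-1}$, each possible value of $Y_1$ is a neighbor of $Y_0$ and contributes $1/\deg(Y_0)$ to the conditional expectation of $\sigma_2$. The expectation of $\sigma_3$ is $\col(X_j\mid X_0,X_k)$. Therefore
\begin{equation}\label{eq:three}
\E\sigma_1\leq\kappa,\qquad \E\sigma_2\leq1,\qquad \E\sigma_3\leq\varepsilon .
\end{equation}

Let $A$ be the event in (d). We \textbf{claim} that
\begin{equation}\label{eq:fourth}
\E\Big[\frac{\mathbf 1_A}{\sigma_1\sigma_2\sigma_3}\Big]\leq t .
\end{equation}
Take an outcome $Y=y$, $W=w$ of positive probability, and write $a=y_0$, $u=y_1$, $v=y_{-1}$. By (Y2), Bayes' rule and (X2),
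\begin{align*}
\Pr(Y=y,\ W=w)&=\Pr(X=y)\,\Pr(X_k=w\mid X_0=a,\ X_1=u,\ X_{-1}=v)\\
&=\Pr(X=y)\,q(w\mid a,v)\,\frac{\mu_{a,w}(u)}{\nu(u\mid a,v)} .
\end{align*}
The last fraction is the value of $\sigma_1\sigma_2$ at this outcome. So the left side of~\eqref{eq:fourth} is at most
\[
\sum_{y,w}\Pr(X=y)\,q(w\mid y_0,y_{-1})\,
\frac{\mathbf 1_{\{y_j\in S(y_0,w,y_k)\}}}{\pi(y_j\mid y_0,y_k)},
\]
where $y$ ranges over the closed walks of length $2k$. Fix $w$ and the half $(y_k,\dots,y_{2k})$, which includes $y_{-1}$ and $y_0$, and sum over $y_1,\dots,y_{k-1}$. By (X2), the conditional probability that $X_j=z$ given this half is $\pi(z\mid y_0,y_k)$, which cancels the denominator. Thus each $z\in S(y_0,w,y_k)$ contributes at most the probability of the half times $q(w\mid y_0,y_{-1})$. These products sum to $1$ over all halves and all $w$. This proves~\eqref{eq:fourth}.

Finally, apply H\"older's inequality to the identity
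\[
\mathbf 1_A=\Big(\frac{\mathbf 1_A}{\sigma_1\sigma_2\sigma_3}\Big)^{1/4}\sigma_1^{1/4}\sigma_2^{1/4}\sigma_3^{1/4}.
\]
By~\eqref{eq:eta}, \eqref{eq:three} and~\eqref{eq:fourth}, we get $\Pr(A)\leq(t\kappa\varepsilon)^{1/4}=\eta$.
\end{proof}

\subsection{Cleaning the Family of Paths}

Let $\cP$ be a family of paths $y=y_1y_2\cdots y_{2k-1}$ that is closed under reversal. For $1\leq i\leq k$, its $i$-th \textbf{layer} is
\[
Z_i=\{y_i: y\in\cP\}.
\]
The layers need not be disjoint. Two vertices $u,v$ are \textbf{linked} in $\cP$ if, for every set $A$ of at most $t$ vertices, some path of $\cP$ from $u$ to $v$ has no internal vertex in $A$.

\begin{lemma}\label{lem:clean}
There is a non-empty family $\cP$ of paths of length $2k-2$ in $G$, closed under reversal, such that $Z_1$ lies on one side of $G$ and the following hold.
\begin{enumerate}
\item[(P1)] For $1\leq i\leq k-1$ and $z\in Z_i$, the set $\{y_{i+1}: y\in\cP,\ y_i=z\}$ has more than $t$ elements.
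\item[(P2)] For $z\in Z_k$ and every set $A$ of at most $t$ vertices, some $y\in\cP$ has $y_k=z$ and $y_1,\dots,y_{k-1}\notin A$.
\item[(P3)] For all $u,u'\in Z_1$, more than $t$ vertices are linked in $\cP$ to both $u$ and $u'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We run a deletion process for every possible value $(a,w)$ of $(Y_0,W)$, and only afterwards choose a value for which it succeeds.

{\bf (1) The deletion process.}
Fix $(a,w)$ and write $\mu=\mu_{a,w}$. Let $\Omega$ be the set of possible values of the walk $Y_1\cdots Y_{2k-1}$ given $Y_0=a$ and $W=w$. It is closed under reversal by (Y1), and the ends of its members are neighbors of $a$. Start with the family $\cP$ of all paths in $\Omega$. Apply the following operations, in some fixed order, for as long as one of them is available. Layers and linked pairs always refer to the current family, and whenever a path is deleted, its reverse is deleted too.
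\begin{enumerate}
\item[(O1)] Suppose that (P1) fails for $i$ and $z\in Z_i$. Record the set in (P1) as $S_i(z)$, and delete all paths with $y_i=z$.
\item[(O2)] Suppose that (P2) fails for $z\in Z_k$ and a set $A$. Record $S_k(z)=A$, and delete all paths with $y_k=z$.
\item[(O3)] Suppose that $u\in Z_1$, and that the set of vertices linked to $u$ has $\mu$-measure less than $2/3$. For each vertex $v$ not linked to $u$, record a set $S(u,v)$ of at most $t$ vertices that meets the interior of every current path from $u$ to $v$. Then delete all paths with $y_1=u$.
\end{enumerate}
Each operation deletes at least one path, so the process stops. Each set is recorded at most once, because an operation permanently removes its vertex from the layer concerned. Sets that are never recorded are taken to be empty. Also, let $S_\ast$ have maximum $\mu$-measure among sets of at most $t$ vertices. All these sets have size at most $t$, and they depend only on $(a,w)$ and their displayed arguments.

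{\bf (2) Choosing $a$ and $w$.}
Call a walk $y\in\Omega$ \textbf{blocked} if at least one of the following holds.
\begin{enumerate}
\item[(B0)] $y$ has a repeated vertex, or $y_1\in S_\ast$.
\item[(B1)] $y$ or its reverse satisfies $y_{i+1}\in S_i(y_i)$ for some $1\leq i\leq k-1$.
\item[(B2)] $y$ or its reverse satisfies $y_j\in S_k(y_k)$ for some $1\leq j\leq k-1$.
\item[(B3)] $y_j\in S(y_1,y_{2k-1})$ for some $2\leq j\leq 2k-2$.
\end{enumerate}
Every path deleted by (O1) or (O2) is blocked, by (B1) or (B2) respectively.

Now let $(a,w)=(Y_0,W)$ be random. By (Y1) and Lemmas~\ref{lem:repeat} and~\ref{lem:avoid}, the probability that $Y_1\cdots Y_{2k-1}$ is blocked is at most
\[
\big(2k^2\varepsilon+\eta^2\big)+(2k-2)\eta^2+(2k-2)\eta+(2k-3)\eta^2
\leq 2k^2\eta^4+4k\eta^2+2k\eta<\frac1{36}.
\]
We may therefore fix $(a,w)$ so that the conditional probability of being blocked is less than $1/36$. For the rest of the proof, probabilities are conditional on this choice. By (Y3), the two ends of the random walk are independent with law $\mu$. By (B0), we have $\mu(S_\ast)<1/36$.

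{\bf (3) Some paths survive.}
Let $D$ be the set of vertices $u$ to which (O3) was applied, listed in the order of application. We \textbf{claim} that $\mu(D)<1/6$.

Suppose not, and let $D'$ be the shortest initial segment of $D$ with $\mu(D')\geq1/6$. Take $u\in D'$, and let $D_u$ be the set of its predecessors in $D$, so that $\mu(D_u)<1/6$. At the moment when (O3) was applied to $u$, the vertices not linked to $u$ had measure greater than $1/3$. Let $V_u$ consist of those among them that lie outside $D_u$. Then $\mu(V_u)>1/6$.

Consider any $y\in\Omega$ from $u$ to a vertex $v\in V_u$. If $y$ belonged to $\cP$ at that moment, then it satisfies (B3). If it did not, then it has a repeated vertex or had already been deleted. Since neither of its ends lies in $D_u$, it cannot have been deleted by (O3). So $y$ is blocked in every case. As the ends are independent, the probability of being blocked is at least
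\[
\sum_{u\in D'}\mu(u)\,\mu(V_u)>\frac1{36}.
\]
This contradiction proves the claim.

A member of $\Omega$ that is missing from the final family is blocked or has an end in $D$. These walks have total probability less than $1/36+2/6<1$. So the final family $\cP$ is non-empty.

Properties (P1) and (P2) hold because (O1) and (O2) are no longer available. Since (O3) is no longer available, the vertices linked to both of two given vertices $u,u'\in Z_1$ have measure at least $1/3$. This exceeds $\mu(S_\ast)$, so there are more than $t$ of them, which is (P3).
\end{proof}

\subsection{Joining Two Arbitrary Vertices}

\begin{proof}[Proof of Proposition~\ref{prop:core}]
Take $\cP$ from Lemma~\ref{lem:clean}, and let $G^\ast$ be the union of its paths, with the bipartition inherited from $G$. Since $\cP$ is closed under reversal, $V(G^\ast)=Z_1\cup\dots\cup Z_k$. Each layer lies on one side, determined by the parity of its index.

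By (P1), a vertex of $Z_i$ with $i<k$ has more than $t$ neighbors in $Z_{i+1}$ in the graph $G^\ast$. By (P2), a vertex of $Z_k$ has more than $t$ neighbors in $Z_{k-1}$. In particular, the minimum degree of $G^\ast$ exceeds $t$.

Let $z,z',S,\ell$ be as in the proposition, with $z\in Z_i$ and $z'\in Z_j$. Then $\ell\equiv i+j\pmod 2$ and $\ell\geq 8k-8\geq 8k-6-i-j$. So we can write
\[
\ell=8k-6-i-j+2m
\]
with an integer $m\geq0$. We build the path in pieces. Each new vertex is chosen outside the set formed by $S$, $z$, $z'$ and the vertices chosen before. This set always has size at most $|S|+\ell+1\leq t$.
\begin{enumerate}
\item Starting from $z$, take $k-i$ steps up through the layers to $Z_k$. Then take $2m$ steps alternating between $Z_{k-1}$ and $Z_k$. By (P2), continue with a path of length $k-1$ to a vertex $u\in Z_1$.
\item Starting from $z'$, take $k-j$ steps up to $Z_k$. By (P2), continue with a path of length $k-1$ to a vertex $u'\in Z_1$.
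\item By (P3), choose a new vertex $v$ linked to both $u$ and $u'$. Join $u$ to $v$, and then $u'$ to $v$, by paths of $\cP$ whose internal vertices are new.
\end{enumerate}
The result is a path from $z$ to $z'$ in $G^\ast-S$. Its length is
\[
(k-i)+2m+(k-1)+(k-j)+(k-1)+2(2k-2)=\ell .\qedhere
\]
\end{proof}

\section{The Sharp Bound for Paths Attached to a Spider}\label{sec:spider}

No cleaning is needed here. We define a random homomorphism and show that it is injective with positive probability.

\begin{proof}[Proof of Theorem~\ref{spider}]
Let $h=v(H)$ and $d=4h^3n^{1/k}$. By Lemma~\ref{lem:mindeg}, a graph with $n$ vertices and at least $8h^3n^{1+1/k}$ edges has a bipartite subgraph $G$ of minimum degree at least $d$. Let $X$ be the random closed walk of length $2k$ in $G$. In the notation of~\eqref{eq:kappa}, we have $\varepsilon=1/(4h^3)$. We construct a random homomorphism $\varphi:H\to G$.

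{\bf (1) The spider.}
Sample $(a,w)$ from the law of $(X_0,X_k)$, and send the center of $T$ to $a$. For each leg independently, sample a walk from the conditional law of $(X_0,\dots,X_k)$ given $X_0=a$ and $X_k=w$. Map the leg onto an initial segment of that walk.

By (X2), the walks of two different legs together form a closed walk distributed as $X$. So by (X1), for any distinct $x,y\in V(T)$ at distance $r$ in $T$, whether on the same leg or not,
\begin{equation}\label{eq:pair}
(\varphi(x),\varphi(y))\ \text{ has the law of }\ (X_s,X_0),\qquad\text{where } s=\min\{r,2k-r\}.
\end{equation}
Note that $1\leq s\leq k$.

{\bf (2) The added paths.}
We map these one after another. Consider an added path of length $\ell$ from $x$ to $y$, and let $s$ be as in~\eqref{eq:pair}. By assumption, $\ell=2k-s+2m$ for an integer $m\geq0$. We start at $\varphi(x)$ and follow the sequence of indices
\[
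s,\ s+1,\ \dots,\ k,\ \underbrace{k-1,\ k,\ \dots,\ k-1,\ k}_{2m\text{ terms}} .
\]
Suppose the current vertex is $z$, the current index is $i$ and the next index is $i'$. We draw the next vertex, with fresh randomness, from the conditional law of $X_{i'}$ given $X_i=z$ and $X_0=\varphi(y)$. By~\eqref{eq:pair} and induction, the pair formed by the current vertex and $\varphi(y)$ always has the law of $(X_i,X_0)$.

At the end of the sequence we are at a vertex $z$ with index $k$. We finish with a \emph{final segment}, drawn from the conditional law of $(X_k,X_{k-1},\dots,X_0)$ given $X_k=z$ and $X_0=\varphi(y)$. Altogether this gives a walk of length $(k-s)+2m+k=\ell$ from $\varphi(x)$ to $\varphi(y)$.

{\bf (3) Injectivity.}
Let $V$ be the image of an internal vertex of an added path. It was drawn either in a single step or as part of a final segment. Let $U$ be the pair $(z,\varphi(y))$ used in that draw, and let $S$ be the set of all images defined before it. Then $|S|\leq h$, and $S$ is conditionally independent of $V$ given $U$. Moreover, $(V,U)$ has one of the two laws
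\[
\big(X_{i+1},(X_i,X_0)\big)\quad\text{or}\quad\big(X_i,(X_k,X_0)\big),\qquad\text{with } 1\leq i\leq k-1 .
\]
Apply Lemma~\ref{lem:spread} with the window $\{i+1,\dots,i+k-1\}$ in the first case and $\{1,\dots,k-1\}$ in the second. It gives $\Pr(V\in S)\leq\sqrt{h\varepsilon}$.

The only pairs of vertices not covered by this estimate are those within $T$ and those within the interior of one final segment. The images of such a pair are distributed as two distinct coordinates of $X$. By Lemma~\ref{lem:repeat}(a), they coincide with probability at most $\varepsilon$. Hence $\varphi$ fails to be injective with probability at most
\[
h\sqrt{h\varepsilon}+\binom h2\varepsilon\leq\frac12+\frac1{8h}<1 .
\]
So $G$ contains a copy of $H$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sub}]
It suffices to prove the bound for a graph containing $H$. We add a new center and join it by a leg to each vertex of the original multigraph.

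If $k$ and all the path lengths are even, give every leg length $k/2$. Then $r=k$ for every path, and Theorem~\ref{spider} applies.

If $k$ is odd, give the legs length $(k-1)/2$ for vertices on one side of $H$, and length $(k+1)/2\leq k-1$ for vertices on the other side. A path between opposite sides has $r=k$, and its length is odd and at least $k$. A path with both ends on the same side has $r=k\pm1$, and its length is even and at least $k+1$. Again Theorem~\ref{spider} applies.
\end{proof}

\begin{Remark}
For a bipartite generalized theta graph with path lengths $k_1\leq k_2\leq\cdots$, put $k=(k_1+k_2)/2$, and let $T$ be the shortest path with a middle vertex as its center. Theorem~\ref{spider} then gives the bound $O(n^{1+1/k})$ of Liu and Yang~\cite{LY}.
\end{Remark}

\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lem:thread}]
Write $\beta=\beta(H)$. By Definition~\ref{def:beta}, every cycle of $H$ has length at least $1/\beta$, and $1/\beta>p+1$ because $\beta<1/3$. Let $F$ be a non-empty subgraph of minimum degree at least $2$. Passing to a component, we may assume that $F$ is connected. If $F$ is a cycle, it contains the required path.

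Otherwise, $F$ is a subdivision of a multigraph $K$, possibly with loops, of minimum degree at least $3$. Then $v(K)\leq 2e(K)/3$, and so
\[
\beta\,e(F)>e(F)-v(F)=e(K)-v(K)\geq e(K)/3 .
\]
Hence some edge of $K$ corresponds to more than $1/(3\beta)$ edges of $F$, and thus to at least $p$ of them. If this edge is not a loop, we have the required path. If it is a loop, it corresponds to a cycle of length greater than $p+1$ in which all vertices but one have degree $2$ in $F$. Such a cycle also contains the required path.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
(a) A shortest cycle shows that $\beta(H)\geq1/g$. Let $F$ be a connected subgraph containing a cycle. A plane drawing of $F$ has $e(F)-v(F)+2$ faces, each of length at least $g$. So $e(F)-v(F)+1\leq 2e(F)/g$. The same inequality is trivial for trees, and follows for disconnected $F$ by summing over components. Thus $\beta(H)\leq2/g$, and Theorem~\ref{main} applies.

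(b) Choose $H\in\cH$ with $\beta=\beta(H)$ as small as possible. Each member of $\cH$ has a subgraph $F$ with $v(F)-(1-\beta)e(F)\leq1$. The deletion argument in the proof of Theorem~\ref{main} therefore handles all members at once, and gives $\ex(n,\cH)=\Omega(n^{1+\beta})$. On the other hand, $\ex(n,H)=O(n^{1+48\beta})$.

(c) A rooted tree is a tree $T$ with a non-empty independent set $R\subsetneq V(T)$ of roots. Its density is $\rho=e(T)/|V(T)\setminus R|\geq1$. It is balanced if every set $B$ of non-roots is incident with at least $\rho|B|$ edges. The power $T^\ell$ consists of $\ell$ copies of $T$ that share their roots and are otherwise disjoint.

Let $B$ be a set of non-roots of $T$. Applying the balance condition to the remaining non-roots shows that $B\cup R$ spans at most $\rho|B|$ edges. Summing over the $\ell$ copies, a subgraph $F$ of $T^\ell$ that contains a root satisfies $e(F)\leq\rho\,(v(F)-1)$. A subgraph with no root is a forest. Hence $\beta(T^\ell)\leq1-1/\rho$. If $T^\ell$ is a forest, its Tur\'an number is $O(n)$. Otherwise Theorem~\ref{main} applies.
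\end{proof}

\end{document}
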